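\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{Remark}[Definition]{Remark}
\newtheorem{Example}[Definition]{Example}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\OD}{\mathscr{O}\!\mathscr{D}}
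\newcommand{\FL}{\mathcal{F}\!\ell}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\om}{\underline{\omega}}
\newcommand{\up}{\mathbf{u}_p}
\newcommand{\dk}{\mathrm{d}\kappa}
\newcommand{\et}{\mathrm{\acute{e}t}}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\ES}{ES}
\DeclareMathOperator{\es}{es}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\End}{End}

\title{Overconvergent Eichler--Shimura decompositions on Siegel eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Diao--Rosso--Wu interpolate the Eichler--Shimura decomposition for $\GSp_4$ around classical cuspidal points of small slope that satisfy a multiplicity-one assumption. We prove the decomposition around every non-critical point of regular weight, classical or not, and in every degree. We show that it does not extend to the whole eigenvariety, and that non-criticality is necessary when the Galois representation has large image. We then give a form of the decomposition which holds at all points of regular weight: each higher Coleman theory is a Sen eigenspace in the \'etale cohomology of a twisted Verma module. Both decomposition theorems hold in every genus, at weights whose Sen weights are distinct.
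\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $X$ be a modular curve over $\Q$, with compactification $\overline{X}$ and Hodge bundle $\om$. The Eichler--Shimura isomorphism expresses the cohomology of $X(\mathbf{C})$ with coefficients in $\Sym^k\mathbf{C}^2$ through modular forms of weight $k+2$. Its $p$-adic counterpart is due to Faltings \cite{Fal}.

\begin{Theorem}[Faltings]
For $k\geq 0$, there is a Hecke- and Galois-equivariant isomorphism
\[
H^1_{\et}(X_{\Cp},\Sym^k\Q_p^2)\otimes\Cp\cong H^0(\overline{X}_{\Cp},\om^{k+2})(-1)\oplus H^1(\overline{X}_{\Cp},\om^{-k})(k).
\]
\end{Theorem}

The finite-slope parts of all three groups move in $p$-adic families. Whether the isomorphism moves with them has been studied by several authors.
\begin{itemize}
\item Andreatta--Iovita--Stevens \cite{AIS} interpolated the projection to $H^0$, and Chojecki--Hansen--Johansson \cite{CHJ} gave a perfectoid construction for Shimura curves. Rodr\'iguez Camargo \cite{RC1} treated the $H^1$-part.
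\item The projection to $H^0$ was constructed for $\GSp_{2g}$ by Diao--Rosso--Wu \cite{DRW1}, and for unitary groups of signature $(1,n)$ by Zhao \cite{Zhao}.
\item Following Pan \cite{Pan}, Boxer--Calegari--Gee--Pilloni \cite[\S 4]{BCGP} related the locally analytic completed cohomology of Shimura varieties of Hodge type to the higher Coleman theory of Boxer--Pilloni \cite{BP}. They work at a single non-Liouville weight. For $\GSp_4$ they obtain a four-step filtration on the ordinary part.
\item Diao--Rosso--Wu \cite{DRW2} considered all four summands for $\GSp_4$ in families. Their main theorem is a decomposition around a \emph{nice-enough} point of the eigenvariety. Such a point is classical and cuspidal, has weight $k_1\geq k_2>0$ and small slope, and satisfies a multiplicity-one assumption.
\end{itemize}

This paper asks at which points of the eigenvariety the decomposition holds, and what replaces it elsewhere.

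\subsection{Main results}\label{ss:main}
Let $G=\GSp_{2g}$. Let $X_n$ be the Siegel variety of a fixed neat tame level and of strict Iwahori level $p^n$, and let $\calX_n$ be a toroidal compactification over $\Cp$. The Bruhat cells of the Siegel flag variety are indexed by a set $W^H$ of $2^g$ Weyl elements. If $V_k$ is the irreducible representation of highest weight $k$, the decomposition of Faltings--Chai \cite[Chapter VI]{FC} reads
\begin{equation}\label{eq:FC}
H^q_{\et}(X_{n,\Cp},V_k)\otimes\Cp\cong\bigoplus_{w\in W^H}H^{q-l(w)}(\calX_n,\om^{w\cdot k}_{\mathrm{alg}})(\lambda_w).
\end{equation}
For $g=2$ we have $W^H=\{w_0,w_1,w_2,w_3\}$ with $l(w_i)=i$, and the terms are as follows.
\[
\begin{array}{c|cccc}
 & w_3&w_2&w_1&w_0\\ \hline
\text{weight of }\om^{w\cdot k}_{\mathrm{alg}}&(k_1+3,k_2+3)&(k_1+3,1-k_2)&(k_2+2,-k_1)&(-k_2,-k_1)\\
\lambda_w&-3&k_2-2&k_1-1&k_1+k_2
\end{array}
\]

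Now let $\kappa$ be a family of $p$-adic weights over a polydisc, with centre $\kappa_0$. The left-hand side of \eqref{eq:FC} is interpolated by the pro-Kummer \'etale cohomology $H^q(\OD_\kappa)$ of the Ash--Stevens distributions. Through the Hodge--Tate period map, the Bruhat stratification gives cohomology groups with supports $H^q_w(\OD_\kappa)$ and a spectral sequence
\begin{equation}\label{eq:ssintro}
\bigoplus_{l(w)=i}H^q_w(\OD_\kappa)\Longrightarrow H^q(\OD_\kappa).
\end{equation}
We write $\Fil_\bullet$ for the resulting increasing filtration. The summands on the right of \eqref{eq:FC} are interpolated by the higher Coleman theories
\[
\HC^q_w(\kappa)=H_w^{q-l(w)}(\om^{w\cdot\kappa})(\chi_w),
\]
where $\chi_w$ is a Galois character of Sen weight $\lambda_w$. We call $\kappa_0$ \emph{Sen-regular} if the $2^g$ numbers $\lambda_w(\kappa_0)$ are distinct. For $g=2$ this is the usual regularity of $\dk_0+\rho$.

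A \emph{point} is a pair $x=(\kappa_0,\phi)$, where $\phi$ is a Hecke eigensystem of finite slope. A subscript $x$ denotes the stalk at $x$. An isomorphism of stalks is the same thing as an isomorphism over a sufficiently small neighbourhood of $x$ in the eigenvariety (\S\ref{ss:stalks}).

\begin{Theorem}[Theorem \ref{thm:morphisms}]\label{thm:A}
On finite-slope parts there are Hecke- and Galois-equivariant morphisms $\ES_w\colon H^q_w(\OD_\kappa)\to\HC^q_w(\kappa)$, compatible with specialisation of the weight.
\end{Theorem}

We call $x$ \emph{critical} if it has a companion point. This is a point of the eigenvariety whose weight is strictly below $\kappa_0$ in the strong linkage order, and whose eigensystem is $\phi$ up to the corresponding twist at $p$ (Definition \ref{def:critical}).

\begin{Theorem}[Theorem \ref{thm:decomposition}]\label{thm:B}
Let $x$ be a non-critical point.
\begin{enumerate}
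\item[(i)] For all $w$ and $q$, the map $\ES_w\colon H^q_w(\OD_\kappa)_x\to\HC^q_w(\kappa)_x$ is an isomorphism.
\item[(ii)] If $\kappa_0$ is Sen-regular, then \eqref{eq:ssintro} degenerates at $x$ and $\Fil_\bullet$ has a unique Galois-equivariant splitting. This gives a Hecke- and Galois-equivariant decomposition
\[
H^q(\OD_\kappa)_x\cong\bigoplus_{w\in W^H}\HC^q_w(\kappa)_x .
\]
\end{enumerate}
\end{Theorem}

There is no assumption of classicality, cuspidality or multiplicity one. By Proposition \ref{prop:criteria}, the following points are non-critical:
\begin{itemize}
\item all points, of any slope, such that $\langle\dk_0+\rho,\beta^\vee\rangle\notin\Z_{>0}$ for every positive root $\beta$;
\item for $g=2$, all points of weight $k_1\geq k_2\geq0$ with $v_p(\phi(U_{p,0}))<k_2+1$ and $v_p(\phi(U_{p,1}))<k_1-k_2+1$.
\end{itemize}
The second class contains the nice-enough points, since these satisfy
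\[
v_p(\phi(U_{p,0}U_{p,1}))<\min(k_2+1,\,k_1-k_2+1).
\]
At dominant weights the decomposition specialises to one of the form \eqref{eq:FC} (Corollary \ref{cor:classical}).

One would like to remove the word `non-critical'. This is not possible: for $g=2$ and every tame level, the decomposition fails at some points of dominant weight (Example \ref{ex:failure}). When the Galois representation is large, we can say exactly where it fails.

\begin{Theorem}[Theorem \ref{thm:converse}]\label{thm:C}
Let $g=2$, and let $x$ be a point of regular weight with large image (Definition \ref{def:large}). The following are equivalent.
\begin{enumerate}
\item[(a)] The point $x$ is non-critical.
\item[(b)] The conclusions of Theorem \ref{thm:B} hold at $x$.
\item[(c)] The map $H^3(\OD_\kappa)_x\to\HC^3_{w_3}(\kappa)_x$ to overconvergent Siegel modular forms is surjective.
\end{enumerate}
If $\kappa_0=k$ is dominant, they are also equivalent to the bijectivity of $H^3(X_n,D_k)_x\to H^3(X_n,V_k)_x$.
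\end{Theorem}

The failure comes from the choice of coefficients. The module $D_\kappa$ is a completed Verma module. For each $w$ there is a \emph{twisted} Verma module $I_w$ (\S\ref{ss:twisted}), which has the same character and is isomorphic to the Verma module at generic weights. With these coefficients no condition on the eigensystem is needed.

\begin{Theorem}[Theorem \ref{thm:allslopes}]\label{thm:D}
Let $x$ be any point of Sen-regular weight, and let $\Theta$ be the Sen operator. For all $w$ and $q$, there is a canonical Hecke- and Galois-equivariant isomorphism
\[
\ker\Big(\Theta-\lambda_w\ \Big|\ \big(H^q_{\et}(X_{n,\overline{\Q}},\widehat{I}_w)\widehat{\otimes}\Cp\big)_x\Big)\cong\HC^q_w(\kappa)_x ,
\]
and the kernel on the left is a direct summand.
\end{Theorem}

\begin{Remark}
We compute the contribution of the $w$-stratum from the cohomology of the nilradical of the stabiliser of $w$. This idea is taken from \cite{Pan} and \cite{BCGP}, and it rests on the geometric Sen theory of Rodr\'iguez Camargo \cite{RC2,RC3}. Completion does not commute with this Lie algebra cohomology in general, because of small denominators, and the problem cannot be avoided in a family through an integral weight. Proposition \ref{prop:infinite} shows that the error has infinite slope. After that, the proofs take place mostly in category $\mathcal{O}$.
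\end{Remark}

\begin{Remark}
For $g=2$ our cohomology groups and filtration are those of \cite{DRW2}, but the morphisms are constructed differently. In \cite[\S 5.2]{DRW2} they come from a morphism of pro-Kummer \'etale sheaves, defined at infinite level. We could not verify that this morphism descends when $w\neq w_3$. Descent requires the highest weight function $e^{\mathrm{hst}}_\kappa$ to be left invariant under the conjugate $w^{-1}N_{\mathrm{Si}}w$ of the Siegel unipotent radical. This fails, for instance, for $w=1$ and $\kappa=(1,0)$, where the function is the upper left matrix entry. We therefore use no theorem of \cite{DRW2}. For $w=w_3$ the two constructions agree (Remark \ref{rem:top}).
\end{Remark}

\begin{Remark}
At weights which are not Sen-regular we prove only Theorems \ref{thm:A} and \ref{thm:B}(i). At singular weights no splitting should be expected in general: in \cite{BCGP} the nilpotent part of the Sen operator is identified with a Cousin map. For $g\geq3$, Sen-regularity is stronger than regularity, and we do not treat the splitting at the remaining regular weights.
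\end{Remark}

\subsection{Outline of the paper}
In \S\ref{s:flag} we introduce loci in the flag variety and twisted Verma modules, and compute their Lie algebra cohomology. In \S\ref{s:sheaves} we attach sheaves to such modules and compare pro-Kummer \'etale with coherent cohomology. In \S\ref{s:cohomology} we pass to finite-slope parts. The main theorems are proved in \S\ref{s:ES}.

\section*{Conventions and notations}
\begin{itemize}
\item $p$ is an odd prime, $v_p(p)=1$, and $L$ is a sufficiently large finite extension of $\Q_p$.
\item Galois-equivariance refers to $\Gal_{\Q_p}$. The cyclotomic character $\chi_{\mathrm{cyc}}$ has Sen weight $1$.
\item We use the basic theory of category $\mathcal{O}$ as in \cite{Hum}, and slope decompositions as in \cite[\S 2.3]{Han} and \cite[\S 6.1]{BP}.
\end{itemize}

\section{The flag variety}\label{s:flag}

\subsection{Preliminaries on \texorpdfstring{$\GSp_{2g}$}{GSp(2g)}}
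We define $G=\GSp_{2g}$ by an antidiagonal form. Let $B=TN$ be the upper triangular Borel subgroup, $\overline{N}$ the opposite of $N$, $\Phi^+$ the set of positive roots and $\rho$ their half sum. Let $\mu(a)=\mathrm{diag}(a1_g,1_g)$, let $P=HU\supset B$ be the Siegel parabolic, and put $d=\dim U$. The group $U$ is abelian. Gothic letters denote Lie algebras.

Let $W^H$ be the set of minimal length representatives of $W_H\backslash W$. For $w\in W^H$ put $P_w=w^{-1}Pw=H_wU_w$ and $\mu_w=w^{-1}\mu w$, and let $\overline{U}_w$ be the opposite of $U_w$. The algebra $\fu_w$ has $l(w)$ negative roots. Their sum is $-\sigma_w$, where $\sigma_w=\rho-w^{-1}\rho$.

Let $T^+$ be the monoid of elements $\tau=\xi(p)$, with $\xi$ a cocharacter of $T$, such that $v_p(\alpha(\tau))\leq0$ for all $\alpha\in\Phi^+$. It contains $\up=\mathrm{diag}(1,p,\dots,p^{2g-1})$. The \emph{depth} of $\nu\in X^*(T)$ is $|\nu|=v_p(\nu(\up))$.

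A \emph{weight} is a continuous character $\kappa\colon T(\Z_p)\to R^\times$, where $R=L\langle Y_1,\dots,Y_m\rangle$ and $m\geq0$. We write $\calU$ for this polydisc and $\kappa_0$ for the value of $\kappa$ at the origin. To \emph{shrink} $\calU$ is to decrease its radius. Put
\begin{equation}\label{eq:lambda}
\chi_w=\kappa(\mu_w(\chi_{\mathrm{cyc}}))\chi_{\mathrm{cyc}}^{-l(w)},\qquad
\lambda_w=\langle\dk,\mu_w\rangle-l(w)=\langle\dk+\rho,\mu_w\rangle-d/2 .
\end{equation}
The $\mu_w$ form the Weyl orbit of $\mu$. Hence the dot action of $W$ on $\dk$ permutes the $\lambda_w$, and a Sen-regular weight is regular.

\subsection{Loci in the flag variety}\label{ss:loci}
Let $\FL$ be the adic space of $P\backslash G$, and let $C_w=P\backslash PwB$ be the Bruhat cell in the special fibre. The map $z\mapsto wz$ identifies $\overline{U}_w$ with an open chart. It has one coordinate $z_\alpha$ for each root $\alpha$ of $\overline{U}_w$, and right multiplication by $\tau\in T^+$ multiplies $z_\alpha$ by $\alpha(\tau)^{-1}$. For integers $a,b\geq0$ put
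\[
Y_w(a,b)=\{|z_\alpha|\leq|p^a|\text{ for }\alpha>0,\quad |z_\alpha|<|p^b|\text{ for }\alpha<0\}.
\]
Then $Y_w(0,0)=\mathrm{sp}^{-1}(C_w)$. The set $\calZ_i=\bigcup_{l(w)\leq i}Y_w(0,0)$ is closed, with quasi-compact complement.

\begin{Lemma}[cf.\ {\cite[\S 3]{BP}}]\label{lem:dynamics}
For $\tau\in T^+$ we have $Y_w(0,0)\tau\subset\bigcup_{v\geq w}Y_v(0,0)$.
\end{Lemma}
\begin{proof}
A point of $Y_w(0,0)$ with values in an affinoid field $(F,F^+)$ has the form $w\bar nn$, with $\bar n\in\overline{N}(F^+)$ and $n\in N(F^+)$. Its translate is $w(\tau^{-1}\bar n\tau)(\tau^{-1}n\tau)$, and $\tau^{-1}n\tau\in N(F^+)$. Points of $w\overline{N}(F)$ specialise into the opposite Schubert variety of $w$. This variety lies in the $N$-stable set $\bigcup_{v\geq w}C_v$.
\end{proof}

By a \emph{locus} we mean a set $\calZ_i\smallsetminus\calZ_j$ with $i>j\geq-1$, or a set $Y_w(a,b)$. A locus $Y$ is a difference of quasi-compact open sets. For $\tau\in T^+$, the intersection $Y\cap Y\tau^{-1}$ is open in $Y\tau^{-1}$ and closed in $Y$. This follows from the lemma in the first case and from the coordinates in the second.

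\subsection{Graded modules and twisted Verma modules}\label{ss:twisted}

\begin{Definition}
Let $\mathfrak{q}$ be one of $\fg$, $\fp_w$, $\fh_w$. A \emph{graded $\mathfrak{q}$-module} is an $R\otimes U(\mathfrak{q})$-module $M=\bigoplus_{\nu\in X^*(T)}M_\nu$, graded compatibly with the root decomposition, with the following properties.
\begin{enumerate}
\item[(i)] Each $M_\nu$ is finite free over $R$, and $\mathfrak{t}$ acts on it by $\dk+\nu$.
\item[(ii)] The degrees $\nu$ which occur lie in finitely many translates of $-\Z_{\geq0}\Phi^+$.
\item[(iii)] We are given free $R^\circ$-lattices $M_\nu^\circ\subset M_\nu$ such that $\mathfrak{q}$ acts by bounded operators with respect to $M^\circ=\bigoplus M_\nu^\circ$.
\end{enumerate}
Morphisms are graded and bounded. We write $\widehat{M}$ for the completion. We let $T(\Z_p)$ act on $M_\nu$ by $\kappa\nu$, and $\tau\in T^+$ by $\nu(\tau)$. An $\fh_w$-module is viewed as a $\fp_w$-module with trivial action of $\fu_w$.
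\end{Definition}

The element $\up$ acts compactly on $\widehat{M}$. When $R=L$, subquotients inherit lattices, and the intersection of two lattices as in (iii) is again one.

Let $\Delta$ and $\nabla$ be the Verma and dual Verma modules of $\fg$ of highest weight $\dk$, placed in degree $0$. Let $\nabla_w$ be the dual Verma module of $\fh_w$ of highest weight $\dk+\sigma_w$, for the Borel subalgebra $\mathfrak{b}\cap\fh_w$. Thus $\nabla_w$ consists of the polynomial functions on $N\cap H_w$. For a large integer $c$, we give $\Delta$ the lattice generated by $p^c\overline{\fn}_{\Z_p}$, and a dual Verma module the analogous dual lattice.

\begin{Lemma}\label{lem:es}
Let $M$ be a graded $\fg$-module with degrees $\leq0$ and $M_0=R$. Let $C^\bullet(\fu_w,M)=\wedge^\bullet\fu_w^\vee\otimes M$ be the Chevalley--Eilenberg complex. Fix a generator of $\det(\fu_w\cap\overline{\fn})$. There is a unique morphism of complexes of graded $\fh_w$-modules
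\[
\es_w\colon C^\bullet(\fu_w,M)\longrightarrow\nabla_w[-l(w)]
\]
which is the identity of $R$ in degree $\sigma_w$.
\end{Lemma}
\begin{proof}
All degrees of the complex are $\leq\sigma_w$. The part of degree $\sigma_w$ is $\det(\fu_w\cap\overline{\fn})^\vee\otimes M_0\subset C^{l(w)}$. By the universal property of $\nabla_w$, a morphism $C^q\to\nabla_w$ is the same as a linear form on $C^q_{\sigma_w}$. This gives $\es_w$, and shows that it kills the image of $C^{l(w)-1}$. It is bounded once $c$ is large.
\end{proof}

Let $A$ be $U_w$ or $\overline{U}_w$, with root coordinates $x_\alpha$. Let $\calL_A$ be the local cohomology of $\mathcal{O}_A$ along $A\cap N$. It is a module over the ring $\calD(A)$ of differential operators, with basis
\[
\prod_{\alpha>0}x_\alpha^{a_\alpha}\prod_{\alpha<0}x_\alpha^{-1-a_\alpha}\qquad(a_\alpha\geq0),
\]
where $x_\alpha$ has degree $-\alpha$. The group $A$ is the big cell of $G/Q$, where $Q$ is the parabolic with Levi $H_w$ that is opposite to $A$. The action of $\fg$ on sections of equivariant bundles over this cell is given by a homomorphism
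\begin{equation}\label{eq:diffops}
\fg\longrightarrow\calD(A)\otimes U(\fh_w).
\end{equation}
So for a graded $\fh_w$-module $E$, the product $\calL_A\otimes E$ is a graded $\fg$-module, with the lattice given by monomials. The Lie algebra of $A$ acts by constant vector fields on $\calL_A$, and $\fh_w$ acts diagonally. We define
\[
J_w=\calL_{U_w}\otimes\nabla_w,\qquad I_w(E)=\calL_{\overline{U}_w}\otimes(E\otimes\det\fu_w),\qquad I_w=I_w(\nabla_w).
\]
These are families of twisted Verma modules in the sense of \cite{AL}. The monomial bases show that $J_w$ and $I_w$ have the same character as $\Delta$. In particular, they receive morphisms from $\Delta$ which are the identity in degree $0$.

Let $R=L$. If $w$ is the longest element of $W^H$, then $I_w=\nabla$, because the $\fn$-invariants of $I_w$ form a line. If $w=1$ and $E$ is the Verma module of $\fh$ of highest weight $\dk$, then $I_1(E)=\Delta$, because it is generated in degree $0$.

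We write $\Delta(\nu)$, $\nabla(\nu)$, $\nabla_w(\nu)$, $J_w(\nu)$ for the modules attached to the weight $\kappa\nu$, with grading shifted by $\nu$. When $R=L$, we write $S(\nu)$ for the simple quotient of $\Delta(\nu)$.

\subsection{Lie algebra cohomology}
We recall the localisation theorems of Beilinson--Bernstein \cite{BB1,BB2}; see also \cite{HM}. Let $\calB$ be the flag variety of a reductive Lie algebra over $\overline{L}$, and let $\eta$ be a character of the abstract Cartan algebra. Let $\calD_\eta$ be the sheaf of twisted differential operators, normalised so that $\mathfrak{b}_z/\fn_z$ acts by $\eta$ on the fibre of a $\calD_\eta$-module at $z\in\calB$. Assume that the associated infinitesimal character is regular.
\begin{enumerate}
\item[(BB1)] For every quasi-coherent $\calD_\eta$-module $\mathcal{M}$ and every $z$, the natural map from $H_\bullet(\fn_z,R\Gamma(\mathcal{M}))_\eta$ to the derived fibre $L_\bullet i_z^*\mathcal{M}$ is an isomorphism. The subscript $\eta$ denotes a generalised eigenspace. This is the fibre at $z$ of the counit of the derived equivalence.
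\item[(BB2)] Among the $\eta$ with a given regular infinitesimal character, there is one for which $\Gamma$ is an exact equivalence onto the modules with that infinitesimal character.
\end{enumerate}

\begin{Proposition}\label{prop:lie}
Let $w\in W^H$.
\begin{enumerate}
\item[(i)] The map $\es_w\colon C^\bullet(\fu_w,J_w)\to\nabla_w[-l(w)]$ is a quasi-isomorphism.
\item[(ii)] Let $R=L$ and let $\kappa$ be Sen-regular. Let $E$ be $\nabla_w$ or the Verma module of the same highest weight, and let $v\in W^H$. The $\lambda_w$-eigenspace of $\mu_v$ on $H^q(\fu_v,I_w(E))$ is isomorphic to $E$ if $(v,q)=(w,l(w))$, and is zero otherwise. Moreover, $\es_w$ is a quasi-isomorphism on the $\lambda_w$-eigenspace of $C^\bullet(\fu_w,I_w)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
An endomorphism of $\nabla_w$ which is bijective in top degree is an automorphism. So the assertions about $\es_w$ follow once the cohomology is known.

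(i) The complex is the tensor product of $\nabla_w$ with the de Rham complex of $\calL_{U_w}$. The cohomology of the latter is the line spanned by $\bigwedge_{\alpha<0}dx_\alpha/x_\alpha$. This line lies in cohomological degree $l(w)$ and has weight zero, so $\fh_w$ acts trivially on it.

(ii) We extend scalars to $\overline{L}$. Put $I=I_w(E)$ and $F=E\otimes\det\fu_w$. Let $\calB$ be the flag variety of $\fg$, and let $\calB_v\subset\calB$ consist of the Borel subalgebras of $\fp_v$. It is the flag variety of $\fh_v$. By (BB2) for $\fh_w$, write $F=\Gamma(\calB_w,\mathcal{F})$ for a $\calD_\eta$-module $\mathcal{F}$. The action map $j\colon\overline{U}_w\times\calB_w\to\calB$ is an affine open immersion, and its image misses $\calB_v$ for $v\neq w$. On its image, $\calD_\eta$ is the external product of the two sheaves of differential operators, compatibly with \eqref{eq:diffops}. Hence
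\[
\mathcal{M}=j_*(\calL_{\overline{U}_w}\boxtimes\mathcal{F})
\]
is a $\calD_\eta$-module with $R\Gamma(\calB,\mathcal{M})=I$. The infinitesimal character of $I$ is that of $\Delta$, so it is regular.

Put $F_v=0$ for $v\neq w$, and $F_w=F[d-l(w)]$. There is a morphism
\[
f_v\colon C_\bullet(\fu_v,I)\to F_v
\]
in the derived category of $\fh_v$-modules. Indeed, let $\mathfrak{a}$ be the ideal of the origin in $\overline{U}_w$. Then \eqref{eq:diffops} sends $\fu_w$ into $\mathfrak{a}\calD(\overline{U}_w)\otimes U(\fh_w)$. The derived fibre of $\calL_{\overline{U}_w}$ at the origin is the trivial line in homological degree $d-l(w)$. We obtain $f_w$ by resolving $\calL_{\overline{U}_w}$ by free $\calD(\overline{U}_w)$-modules and reducing modulo $\mathfrak{a}$.

For $z\in\calB_v$ put $\Psi_z=H_\bullet(\fn_z/\fu_v,-)_\eta$. By (BB1) for $\fh_w$ we have $\Psi_z(F_v)=L_\bullet i_z^*\mathcal{M}$; for $v\neq w$ both sides vanish. Thus $\Psi_z(f_v)$ is the map of (BB1) for $\fg$, and it is an isomorphism.

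We have $H_{d-q}(\fu_v,I)=H^q(\fu_v,I)\otimes\det\fu_v$. Let $C$ be the localisation of the cone of $f_v$ at the eigenvalue $\lambda_w+d$ of the central element $\mu_v$. Then $\Psi_z(C)=0$ for all $z\in\calB_v$, and we must show that $C$ is acyclic.

By the Casselman--Osborne theorem, the infinitesimal characters of $\fh_v$ in $H^\bullet(\fu_v,I)$ are among the conjugates of those of the $\nabla_y$, $y\in W^H$. The element $\mu_v$ takes the value $\lambda_y$ on the $y$-th one. By Sen-regularity, only the infinitesimal character of $\eta$ occurs in $H^\bullet(C)$. The weights of $H^\bullet(C)$ are bounded above and have finite multiplicities. So $H^\bullet(C)$ has finite length, and its constituents are global sections of $(N\cap H_v)$-equivariant coherent $\calD_\eta$-modules on $\calB_v$.

Suppose that $H^\bullet(C)\neq0$. Choose $z$ in an orbit which is open in the union of the supports of these modules. By Kashiwara's theorem, $\Psi_z$ of each constituent is concentrated in one degree, namely the codimension of the orbit. It is non-zero for at least one constituent. No cancellation is then possible, and $\Psi_z(C)\neq0$. This is a contradiction.
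\end{proof}

\section{Overconvergent automorphic sheaves}\label{s:sheaves}

\subsection{Sheaves attached to graded modules}\label{ss:sheaves}
Let $\calG_s$ be the affinoid group generated by $T(\Z_p)$ and the elements congruent to $1$ modulo $p^s$. Then $K_n=\calG_n(\Q_p)$ is the strict Iwahori subgroup. Let $\calX_\infty\to\calX_n$ be the pro-Kummer \'etale $K_n$-torsor of infinite level, and let $\pi_{\mathrm{HT}}\colon\calX_\infty\to\FL$ be the Hodge--Tate period map \cite{PS,RC3}. A $K_n$-stable subset of $\FL$ determines a subset of $\calX_n$, which we denote by the same letter. The $\calZ_i$ are $K_n$-stable, and so is $Y_w(a,b)$ for $a,b<n$.

Each argument below involves finitely many graded modules, together with their subquotients. We take $s$ so large that the Lie algebra actions integrate to analytic actions of $\calG_{s-1}$, or of $\calG_{s-1}\cap P_w$, preserving the lattices. We then take $n\geq s+2$.

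For a graded $\fg$-module $M$, let $\scrO M$ be the descent of $\widehat{\scrO}\widehat{\otimes}\widehat{M}$ from $\calX_\infty$ to the pro-Kummer \'etale site of $\calX_n$. Let $\scrO^+M$ be its integral version.

Now fix $w$ and put $\calP_s=\calG_s\cap P_w$. Over the polydisc $\mathcal{S}_w=\{|z_\alpha|\leq|p^s|\}$, write $\pi_{\mathrm{HT}}(y)=w\,\mathfrak{z}(y)$ with $\mathfrak{z}(y)\in\overline{U}_w$. For $\gamma\in K_n$, define the automorphy factor $\mathbf{j}(y,\gamma)\in\calP_s$ by
\[
\mathfrak{z}(y)\gamma=\mathbf{j}(y,\gamma)\mathfrak{z}(y\gamma).
\]
If $\gamma\equiv1$ modulo $p^m$, then so is $\mathbf{j}(y,\gamma)$. For an analytic Banach representation $V$ of $\calP_s$, let $\scrO V$ be the sheaf on $\mathcal{S}_w$ obtained from $\widehat{\scrO}\widehat{\otimes}V$ by the descent datum $f(y)=\mathbf{j}(y,\gamma)f(y\gamma)$. This defines $\scrO M$ and $\scrO^+M$ for a graded $\fp_w$-module $M$. For a $\fg$-module, $f\mapsto\mathfrak{z}f$ identifies the two definitions.

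Let $\upsilon$ be the projection to the Kummer \'etale site. For a graded $\fh_w$-module $E$ put
\[
\om(E)=\upsilon_*\scrO E .
\]
We recall its description from \cite[\S\S 4.6, 6.3]{BP} and \cite[\S 4]{RC3}. The pullback of the $H$-torsor $U\backslash G\to\FL$ is the Hodge torsor, twisted by $\Z_p(1)$ through $\mu$. The Levi part of $\mathbf{j}$ defines a reduction of the Hodge torsor to $\calG_s\cap H_w$. This reduction is an open subspace. It is defined over $\Q_p$, since the group contains $\mu_w(\Z_p^\times)$, and it is locally trivial after a finite increase of the level. The sheaf $\om(E)$ is associated with it. This has two consequences.
\begin{itemize}
\item $\om(E)$ is a locally projective Banach sheaf, and its analytic and Kummer \'etale cohomologies agree.
\item If $\mu_w(\Z_p^\times)$ acts on $E$ by a character $\chi$, then $\om(E)$ is the base change of a sheaf over $\Q_p$, with Galois action twisted by $\chi\circ\chi_{\mathrm{cyc}}$.
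\end{itemize}
In particular $\om(\nabla_w)=\om^{w\cdot\kappa}(\chi_w)$, where $\om^{w\cdot\kappa}$ is the overconvergent automorphic sheaf modelled on an analytic induction. For $g=2$ it is the sheaf $\om_{n,r}^{w_3^{-1}w\kappa+k_w}$ of \cite{DRW2}, up to the radius of analyticity.

\subsection{Hecke operators}\label{ss:hecke}
For a locus $Y$, let $R\Gamma_Y$ denote cohomology with support in $Y$ of an open set in which $Y$ is closed. For $\tau\in T^+$, consider the two maps $p_1,p_2$ from level $K_n\cap\tau K_n\tau^{-1}$ to $\calX_n$, induced by $1$ and $\tau$. Since $\mathfrak{z}(y\tau)=\tau^{-1}\mathfrak{z}(y)\tau$, in both constructions above $f\mapsto\tau f(\,\cdot\,\tau)$ defines a map $p_2^*\scrO M\to p_1^*\scrO M$ wherever both sheaves exist. With $Y'=Y\cap Y\tau^{-1}$, we define $[\tau]$ as the composition
\[
R\Gamma_Y(\scrO M)\to R\Gamma_{Y'}(p_2^*\scrO M)\xrightarrow{\tau}R\Gamma_{Y'}(p_1^*\scrO M)\to R\Gamma_Y(p_1^*\scrO M)\xrightarrow{\mathrm{tr}}R\Gamma_Y(\scrO M).
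\]
The first map is pullback followed by restriction, and the third is corestriction; see \S\ref{ss:loci}. The same formula applies to $\om(E)$, and fixes our normalisation on the coherent side.

The cone decomposition has to be refined for $p_2$ to exist. This does no harm, because the Kummer \'etale cohomology of $\scrO^+/p$ is almost invariant under log blow-ups \cite[\S 5]{Shao}. That statement is local on the base, so it also holds for $\scrO^+M$.

The Iwahori decomposition gives $[\tau][\tau']=[\tau\tau']$. We put $U_p=[\up]$. For $g=2$ we also put $U_{p,0}=[\mathrm{diag}(1,1,p,p)]$ and $U_{p,1}=[\mathrm{diag}(1,p,p,p^2)]$. Let $\mathbb{T}$ be generated by the $[\tau]$ and the spherical Hecke operators away from $p$. The latter commute with $\pi_{\mathrm{HT}}$, and so with all our constructions.

\begin{Lemma}\label{lem:indep}
After inverting $U_p$, the groups $H^q_Y(\scrO M)$ and $H^q_Y(\om(E))$ do not depend on $n$. For $Y=Y_w(a,b)$ they do not depend on $(a,b)$.
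\end{Lemma}
\begin{proof}
This is the argument of \cite[\S 5]{BP}. If $a'-a$ and $b-b'$ lie in $\{0,1\}$, there is a corestriction-restriction map $r$ from $Y_w(a,b)$ to $Y_w(a',b')$. As $\up$ scales each coordinate by a non-trivial power of $p$, the formula for $U_p$ also defines a map $r'$ in the other direction. We have $rr'=U_p$ and $r'r=U_p$.

For the level, consider $K_{n+1}\subset (K_n\cap B)(K_{n+1}\cap\overline{N})\subset K_n$. Pullback for the first inclusion and trace for the second are $\mathbb{T}$-equivariant. Again $U_p$ factors through each of them. This is because $\up(K_{n+1}\cap N)\up^{-1}\supset K_n\cap N$ and $\up(K_n\cap\overline{N})\up^{-1}\subset K_{n+1}$.
\end{proof}

From now on $U_p$ is inverted on all cohomology groups. We write $H^q_w(M)$ and $H^q_w(\om(E))$ when $Y=Y_w(a,b)$, and $H^q(M)$ when $Y=\FL$. For a graded $\fg$-module $M$, the closed sets $\calZ_i$ give a Hecke- and Galois-equivariant spectral sequence, with first page
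\begin{equation}\label{eq:ss}
\bigoplus_{l(w)=i}H^q_w(M)\Longrightarrow H^q(M).
\end{equation}
Lemma \ref{lem:dynamics} shows that $\mathbb{T}$ respects the direct sum. The filtration $\Fil_i$ on the abutment is the image of $H^q_{\calZ_i}(\scrO M)$.

Let $D^r_\kappa$ be the module of $r$-analytic distributions of Ash--Stevens. The Dirac distribution defines an injection $\widehat{\Delta}\to D^r_\kappa$, and a power of $\up$ maps $D^r_\kappa$ continuously into $\widehat{\Delta}$. Therefore
\[
H^q(\OD_\kappa)=H^q(\Delta),\qquad H^q_w(\OD_\kappa)=H^q_w(\Delta),
\]
compatibly with \eqref{eq:ss}. In the same way, $\HC^q_w(\kappa)=H_w^{q-l(w)}(\om(\nabla_w))$ does not depend on the radius of analyticity.

\subsection{Pro-Kummer \'etale and coherent cohomology}
We use the following results of Rodr\'iguez Camargo: \cite[Theorems 1.0.3 and 1.0.4]{RC2} and \cite[Theorem 1.1.4]{RC3}.

\begin{Theorem}[Rodr\'iguez Camargo]\label{thm:RC}
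Let $\mathscr{F}$ be an $\widehat{\scrO}$-module on an open subspace of $\calX_n$. Suppose that, Kummer \'etale locally, it has a $p$-complete lattice which is almost free modulo some $p^\epsilon$. Then $\mathscr{F}$ carries a functorial Higgs field $\theta\colon\mathscr{F}\to\mathscr{F}\otimes\Omega^1(\log)(-1)$, and naturally
\[
R^i\upsilon_*\mathscr{F}=\upsilon_*H^i(\theta,\mathscr{F}).
\]
The sheaf $\Omega^1(\log)^\vee\otimes\widehat{\scrO}(1)$ is identified with the nilradical of the parabolic subalgebra fixing $\pi_{\mathrm{HT}}$. If $\mathscr{F}$ comes from a locally analytic Banach representation of $K_n$, then $\theta$ is the action of this nilradical.
\end{Theorem}

The hypothesis holds for $\scrO V$, for any analytic Banach representation $V$ of $\calP_s$, by the congruence satisfied by $\mathbf{j}$. The Higgs complex of $\scrO V$ becomes $\widehat{\scrO}\widehat{\otimes}C^\bullet(\fu_w,V)$ on $\calX_\infty$. Indeed, this is the theorem when $V$ extends to $\calG_s$. In general, $V$ embeds in $\mathcal{O}(\calP_s)\widehat{\otimes}V$ by the orbit map, the latter is a quotient of $\mathcal{O}(\calG_s)\widehat{\otimes}V$, and $\theta$ is functorial.

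\begin{Proposition}\label{prop:higgs}
Let $M$ be a graded $\fp_w$-module. On $\mathcal{S}_w$ there is a quasi-isomorphism $\om(C^\bullet(\fu_w,M))\simeq R\upsilon_*\scrO M$, functorial in $M$ and in the weight. It induces Hecke- and Galois-equivariant isomorphisms
\[
H^q_w(M)\cong H^q_w\big(\om(C^\bullet(\fu_w,M))\big).
\]
The same holds for bounded complexes.
\end{Proposition}
\begin{proof}
We use an overconvergent form of the resolution by the period sheaf $\scrO\mathbb{C}$; compare \cite[\S 5]{RC3}. For rational $0<\epsilon<1$, let $\mathcal{A}_\epsilon\subset U_w$ be the polydisc of radius $|p|^{s-\epsilon}$. The group $\calP_s$ acts on it by affine transformations. Let
\[
\Omega^\bullet_\epsilon=\Omega^\bullet(\mathcal{A}_\epsilon)\widehat{\otimes}\widehat{M}
\]
be the de Rham complex, with the diagonal action. It contains $\widehat{M}$ as the constants. For $\epsilon'<\epsilon$, radial integration is a bounded homotopy between the restriction $\Omega_\epsilon^\bullet\to\Omega^\bullet_{\epsilon'}$ and evaluation at the origin. Hence $\scrO M\to\varinjlim_\epsilon\scrO\Omega^\bullet_\epsilon$ is a quasi-isomorphism.

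Put $C^q=C^q(\fu_w,M)$. The substitution $f\mapsto(u\mapsto u^{-1}f(u))$ identifies $\Omega^q_\epsilon$ with $\mathcal{O}(\mathcal{A}_\epsilon)\widehat{\otimes}\widehat{C}^q$, where now $\fu_w$ acts on the first factor only. So the $\fu_w$-invariants of $\Omega^\bullet_\epsilon$ form the complex $\widehat{C}^\bullet$. By the same homotopy, the transition maps vanish on the cohomology of the Higgs complex of $\scrO\Omega^q_\epsilon$ in positive degrees. The functors $R^i\upsilon_*$ commute with filtered colimits. Theorem \ref{thm:RC} thus gives
\[
R\upsilon_*\varinjlim_\epsilon\scrO\Omega^q_\epsilon=\om(C^q).
\]
This proves the first assertion. The construction is functorial, commutes with Galois, and commutes with pullback and trace in the level.

It remains to check the compatibility with $\tau\colon p_2^*\scrO M\to p_1^*\scrO M$ on $\mathcal{S}_w\cap\mathcal{S}_w\tau^{-1}$. There $\mathbf{j}$ takes values in $\calP_s\cap\tau\calP_s\tau^{-1}$, so we may also resolve $p_1^*\scrO M$ using the polydiscs $\mathcal{A}_\epsilon\cap\tau\mathcal{A}_\epsilon\tau^{-1}$. The pullback by $p_1$ of the original resolution maps to this one by restriction. The pullback by $p_2$ maps to it by $\tau$ followed by restriction. On $\fu_w$-invariants, these two maps are the identity and the action of $\tau$ on $\widehat{C}^\bullet$, as required.
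\end{proof}

If $\fu_w$ acts trivially on $E$, then $E$ is a direct summand of $C^\bullet(\fu_w,E)$. So $H_w^q(\om(E))$ is a functorial direct summand of $H^q_w(E)$, and vanishing results for the latter apply to the former.

\section{Overconvergent cohomology groups}\label{s:cohomology}

\subsection{Slope estimates}
Let $C$ be a bounded complex of graded $\fg$-modules and let $Y$ be any locus. We also allow $\fp_w$-modules, with $Y=Y_w(s,s)$. We scale the lattices so that the differentials preserve them, and put
\[
\mathsf{K}=R\mathrm{Hom}\big(\fm_{\Cp},R\Gamma_Y(\scrO^+C)\big).
\]
This complex is derived $p$-complete, by the almost acyclicity of $\scrO^+/p^m$ on log affinoid perfectoid objects \cite[Theorem 5.4.3]{DLLZ}. By quasi-compactness, $\mathsf{K}[1/p]=R\Gamma_Y(\scrO C)$. If $p^b\tau$ preserves $C^\circ$, then $p^b[\tau]$ acts on $\mathsf{K}$. By the derived Nakayama lemma,
\begin{equation}\label{eq:nak}
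1-p^\epsilon\psi\text{ is an automorphism of }\mathsf{K}\quad\text{for every endomorphism }\psi\text{ and }\epsilon\in\Q_{>0}.
\end{equation}

\begin{Lemma}\label{lem:slope}
Suppose that $v_p(\nu(\tau))\geq b$ for all degrees $\nu$ of $C$, where $b\in\Z$. Then $1+\sum_{i\geq1}a_i[\tau]^i$ is bijective on $H^\bullet_Y(\scrO C)$, for any finitely many $a_i\in R\widehat{\otimes}\Cp$ with $|p^{ib}a_i|<1$. In other words, $[\tau]$ has no slope smaller than $b$.
\end{Lemma}
\begin{proof}
The operator $p^{-b}[\tau]$ acts on $\mathsf{K}$. Apply \eqref{eq:nak}.
\end{proof}

An acyclic complex of graded modules need not remain acyclic after completion. The next result shows that finite-slope cohomology does not see this.

\begin{Proposition}\label{prop:infinite}
Suppose that $C$ is acyclic before completion. Then $Q(U_p)$ is bijective on $H^\bullet_Y(\scrO C)$ for every $Q\in(R\widehat{\otimes}\Cp)[X]$ with $Q(0)=1$. In particular, the slope-$\leq h$ part vanishes for every $h$.
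\end{Proposition}
\begin{proof}
Suppose that $C$ lies in $e$ consecutive cohomological degrees. Choose $b\geq0$ such that $t=p^b\up$ preserves $C^\circ$. Write $Q=1-Xq(X)$, and choose $b'\geq0$ such that $p^{b'}q(U_p)$ acts on $\mathsf{K}$. Fix an integer $c>e(b+b')$.

Only finitely many degrees $\nu$ of $C$ have depth $\leq c$. For each of them, the cohomology of $C_\nu^\circ$ is a finite $R^\circ$-module which is $p$-power torsion. So there is $a\geq0$ such that $p^a$ kills $H^\bullet(C^\circ_\nu/p^k)$ for all these $\nu$ and all $k$. On the other degrees, $t^m$ is divisible by $p^{mc}$. Hence, for every $m\geq1$,
\[
p^at^m=0\quad\text{on }H^\bullet(C^\circ/p^{mc}).
\]
The point is that $a$ does not depend on $m$.

On $\calX_\infty$ we have $\scrO^+C/p^{mc}=\scrO^+\otimes_{\Z_p}C^\circ/p^{mc}$, and $\scrO^+$ is flat over $\Z_p$. So the morphism between pullbacks of $\scrO^+C/p^{mc}$ induced by $p^at^m$ is zero on cohomology sheaves. A composition of $e$ such morphisms is zero in the derived category. The morphism induced by $p^{ae}t^{me}$ is such a composition. (For $\fp_w$-modules, note that if $y$ and $y\up^{me}$ lie in $\mathcal{S}_w$, then so do the intermediate translates.) It follows that $p^{ae}(p^bU_p)^{me}$ is zero on $\mathsf{K}/p^{mc}$. Therefore it equals $p^{mc}\psi$ for some endomorphism $\psi$ of $\mathsf{K}$. On $\mathsf{K}[1/p]$ we get
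\[
\big(U_pq(U_p)\big)^{me}=p^{\,m(c-eb-eb')-ae}\,\psi\circ\big(p^{b'}q(U_p)\big)^{me}.
\]
For $m>ae$ the exponent is positive. By \eqref{eq:nak}, $1-(U_pq(U_p))^{me}$ is then invertible, and so is its factor $Q(U_p)$.
\end{proof}

\subsection{Slope decompositions and stalks}\label{ss:stalks}

\begin{Lemma}\label{lem:finite}
Fix $h$ and a bounded complex $C$ of graded modules. After shrinking $\calU$, the groups $H^q_Y(\scrO C)$ have slope-$\leq h$ decompositions for $U_p$. So do the groups $H^q_w(\om(C))$, in the case of $\fh_w$-modules. The slope-$\leq h$ parts are finite over $R\widehat{\otimes}\Cp$, and they commute with further shrinking.
\end{Lemma}
\begin{proof}
For a single sheaf $\om(E)$ this is the finiteness theorem of higher Coleman theory. The sheaf is locally projective, so $R\Gamma_{Y_w(s,s)}(\om(E))$ is computed by a bounded \v{C}ech complex of projective Banach modules. The operator $U_p$ factors through the corestriction-restriction map from $Y_w(s-1,s+1)$ to $Y_w(s,s)$, and $\up$ is compact on $\widehat{E}$. Hence $U_p$ is compact by \cite[\S 2.5]{BP}, as in \cite[Theorem 6.4.3]{BP}, and \cite[\S 6.1]{BP} applies.

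The assertion has the two-out-of-three property in long exact sequences. So it passes to complexes, then to $H_w^q(C)$ by Proposition \ref{prop:higgs}, and then to all loci.
\end{proof}

A \emph{point} is a pair $x=(\kappa_0,\phi)$, where $\phi\colon\mathbb{T}\to L$ is a homomorphism with $\phi(U_p)\neq0$. Let $R^\dagger$ be the colimit of $R\widehat{\otimes}_{\Q_p}\Cp$ as $\calU$ shrinks. It is a finite product of noetherian henselian local rings, with Jacobson radical $\fm=(Y_1,\dots,Y_m)$.

Let $\mathsf{H}$ be one of the above groups, and take $h\geq v_p(\phi(U_p))$. The colimit of $\mathsf{H}^{\leq h}$ as $\calU$ shrinks is finite over $R^\dagger$, so it splits according to the residual eigensystems of $\mathbb{T}$. The \emph{stalk} $\mathsf{H}_x$ is the factor belonging to $\phi$. In the notation of \cite{DRW2}, it is the colimit of $e_{\mathcal{V}}\mathsf{H}^{\leq h}$ over neighbourhoods $\mathcal{V}$ of $x$. When $R=L$, it is a generalised eigenspace.

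\begin{Lemma}\label{lem:fibre}
The largest $q$ with $H^q_Y(\scrO C)_x\neq0$ is the same for $C$ and for its fibre $C\otimes_RL$, and specialisation is surjective in that degree. In particular, if all stalks at $x$ vanish for the fibre, then they vanish for $C$. The same holds for $H^q_w(\om(C))_x$.
\end{Lemma}
\begin{proof}
The lattices are free, so the Koszul complex of $Y_1,\dots,Y_m$ on $\widehat{C}$ resolves the completion of the fibre. This gives a spectral sequence from $\mathrm{Tor}^R_i(H^q_Y(\scrO C)_x,L)$ to the cohomology of the fibre. Apply Nakayama's lemma in the top degree.
\end{proof}

When $R=L$, Proposition \ref{prop:infinite} shows that the stalks do not depend on the lattice. Thus they form cohomological functors on the underlying algebraic modules. We will use this without comment.

\subsection{Sen operators}\label{ss:sen}
Let $M$ be a graded $\fg$-module. Each $M^\circ/p^m$ is a union of finite $K_n$-modules. The primitive comparison theorem \cite[Corollary 4.6.7 and Theorem 6.2.1]{DLLZ} therefore gives
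\begin{equation}\label{eq:betti}
H^q(M)^{\leq h}=\mathsf{V}\widehat{\otimes}_{\Q_p}\Cp,\qquad\mathsf{V}=H^q_{\et}(X_{n,\overline{\Q}},\widehat{M})^{\leq h}.
\end{equation}
Here $\mathsf{V}$ is computed by a Borel--Serre complex as in \cite{Han}. It is a finite $R$-module with a continuous action of $\Gal_\Q$.

Let $\mathsf{M}$ be a finite $R^\dagger$-module with a semilinear Galois action that is continuous on each $\mathsf{M}/\fm^j\mathsf{M}$. We call $\mathsf{M}$ a \emph{Sen module} if it has an endomorphism $\Theta$ inducing the Sen operator \cite{Sen1} on each of these finite-dimensional $\Cp$-representations. By Krull's intersection theorem, $\Theta$ is unique and commutes with all Galois-equivariant $R^\dagger$-linear maps. By the Artin--Rees lemma, Galois-stable subquotients of Sen modules are Sen modules.

For $\lambda\in R$, let $\mathsf{M}[\lambda]$ be the largest direct factor on which $\Theta-\lambda$ is nilpotent modulo $\fm$. It exists because $R^\dagger$ is henselian, and $\mathsf{M}\mapsto\mathsf{M}[\lambda]$ is exact.

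\begin{Lemma}\label{lem:sen}
\begin{enumerate}
\item[(i)] $H^q(M)_x$ is a Sen module.
\item[(ii)] Let $C$ be a bounded complex of graded $\fh_w$-modules on which $\mu_w$ acts by a scalar $\lambda\in R$. Then $H^q_w(\om(C))_x$ is a Sen module with $\Theta=\lambda$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Sen \cite{Sen2} attaches to a continuous homomorphism from $\Gal_{\Q_p}$ to the units of a Banach algebra $\mathsf{B}$ an operator in $\mathsf{B}\widehat{\otimes}\Cp$, functorially in $\mathsf{B}$. For (i), apply this to $\mathsf{B}=\End_R(\mathsf{V})$ in \eqref{eq:betti}. In (ii), by \S\ref{ss:sheaves}, the group is the base change of a finite $R$-module, twisted by a character of Sen weight $\lambda$.
\end{proof}

\section{The overconvergent Eichler--Shimura morphisms}\label{s:ES}

\subsection{Overconvergent Eichler--Shimura morphisms in families}

\begin{Theorem}\label{thm:morphisms}
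Let $M$ be a graded $\fg$-module with degrees $\leq0$ and $M_0=R$. There are Hecke- and Galois-equivariant morphisms
\[
\ES_w\colon H^q_w(M)\longrightarrow\HC^q_w(\kappa).
\]
They commute with specialisation of the weight, and with morphisms of such modules which are the identity in degree $0$. For $M=J_w$ they are isomorphisms on the stalks at every point.
\end{Theorem}
\begin{proof}
Compose the isomorphism of Proposition \ref{prop:higgs} with the map induced by $\es_w$. The compatibilities follow from the uniqueness in Lemma \ref{lem:es}. For $M=J_w$, the cone of $\es_w$ is acyclic by Proposition \ref{prop:lie}(i), and Proposition \ref{prop:infinite} applies.
\end{proof}

Theorem \ref{thm:A} is the case $M=\Delta$.

\begin{Remark}\label{rem:top}
If $l(w)=d$, then $\es_w$ comes from a morphism of $\fp_w$-modules $\Delta\to\nabla_w\otimes\det\fu_w$. It gives the morphism of sheaves $\OD_\kappa\to\widehat{\om}^{\kappa}$ of \cite{DRW1,DRW2}. By the functoriality in Proposition \ref{prop:higgs}, $\ES_w$ is then their morphism, up to the normalisation of the Kodaira--Spencer isomorphism.
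\end{Remark}

\subsection{The decomposition at non-critical points}
Let $\calE^{\mathrm{oc}}$ be the set of points $x$ with $H^\bullet(\OD_{\kappa_0})_x\neq0$. Let $\calE^{\mathrm{aut}}$ be the set of points with $\HC_w^\bullet(\kappa_0)_x\neq0$ for some $w$. These are the points of the Betti and the coherent eigenvariety, formed with all cohomological degrees.

Let $\Lk(\kappa_0)$ be the finite set of $\nu\neq0$ such that $S(\nu)$ is a constituent of $\Delta\otimes_RL$. We need two facts from the theorems of Verma and Bernstein--Gelfand--Gelfand \cite[\S 5.1]{Hum}. Let $\nu\in\Lk(\kappa_0)$.
\begin{itemize}
\item Over $L$, the module $\Delta(\nu)$ embeds in $\Delta$. In particular $\nu+\Lk(\kappa_0\nu)\subset\Lk(\kappa_0)$.
\item We have $\nu\leq-m_\beta\beta$ for some $\beta\in\Phi^+$ such that $m_\beta=\langle\dk_0+\rho,\beta^\vee\rangle$ is a positive integer.
\end{itemize}
By \eqref{eq:lambda}, the weights $\kappa_0$ and $\kappa_0\nu$ have the same set of $\lambda_w$.

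\begin{Definition}\label{def:critical}
For a point $x=(\kappa_0,\phi)$ and $\nu\in\Lk(\kappa_0)$, put $x^\nu=(\kappa_0\nu,\phi^\nu)$. Here $\phi^\nu=\phi$ away from $p$, and $\phi^\nu([\tau])=\nu(\tau)^{-1}\phi([\tau])$. We call $x$ \emph{critical} if $x^\nu\in\calE^{\mathrm{aut}}$ for some $\nu\in\Lk(\kappa_0)$.
\end{Definition}

The twist is chosen so that the stalk at $x$ for a module shifted by $\nu$, such as $J_w(\nu)$, is the stalk at $x^\nu$ for the unshifted module of weight $\kappa_0\nu$.

\begin{Lemma}\label{lem:simple}
Let $R=L$ and let $x$ be non-critical. Then $H^\bullet_w(S(\nu))_x=0$ for all $w$ and all $\nu\in\Lk(\kappa_0)$.
\end{Lemma}
\begin{proof}
We use increasing induction on $\nu$. By Theorem \ref{thm:morphisms},
\[
H^q_w(J_w(\nu))_x=\HC^q_w(\kappa_0\nu)_{x^\nu}=0\quad\text{for all }q.
\]
The module $J_w(\nu)$ has the character of $\Delta(\nu)$, so it has the same constituents. These are $S(\nu)$, once, and certain $S(\nu')$ with $\nu'<\nu$ and $\nu'\in\Lk(\kappa_0)$. The long exact sequences give the claim.
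\end{proof}

\begin{Theorem}\label{thm:decomposition}
Let $x$ be a non-critical point.
\begin{enumerate}
\item[(i)] $\ES_w\colon H^q_w(\OD_\kappa)_x\to\HC^q_w(\kappa)_x$ is an isomorphism for all $w$ and $q$.
\item[(ii)] Suppose that $\kappa_0$ is Sen-regular. Then the $\ES_w$ induce isomorphisms
\[
\Gr_iH^q(\OD_\kappa)_x\cong\bigoplus_{l(w)=i}\HC^q_w(\kappa)_x .
\]
The filtration has a unique Galois-equivariant $R^\dagger$-linear splitting. It is Hecke-equivariant, and identifies $\HC^q_w(\kappa)_x$ with the kernel of $\Theta-\lambda_w$.
\end{enumerate}
\end{Theorem}
\begin{proof}
(i) The map factors through the isomorphism $H^q_w(J_w)_x\cong\HC^q_w(\kappa)_x$. So we must show that $H^\bullet_w(C)_x=0$ for the complex $C=[\Delta\to J_w]$. By Lemma \ref{lem:fibre} we may assume $R=L$. The two terms of $C$ have the same constituents, and the map is bijective in degree $0$. Hence all constituents of its kernel and cokernel are of the form $S(\nu)$ with $\nu\in\Lk(\kappa_0)$. We conclude by Lemma \ref{lem:simple}.

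(ii) By (i) and Lemma \ref{lem:sen}, the stalk of \eqref{eq:ss} is a spectral sequence of Sen modules, and $\Theta=\lambda_w$ on the term indexed by $w$. For $v\neq w$, the difference $\lambda_v-\lambda_w$ is a unit in $R^\dagger$. So all differentials vanish, which gives the graded pieces. It follows that $\prod_w(\Theta-\lambda_w)$ kills $H^q(\OD_\kappa)_x$. Hence this module is the direct sum of the $\ker(\Theta-\lambda_w)$, and each kernel maps isomorphically to the corresponding summand of $\Gr_{l(w)}$. Hecke operators and Galois-equivariant splittings commute with $\Theta$. This gives the remaining assertions.
\end{proof}

\begin{Proposition}\label{prop:criteria}
Let $x=(\kappa_0,\phi)$ be a point.
\begin{enumerate}
\item[(i)] Suppose that for each $\beta\in\Phi^+$ with $m_\beta\in\Z_{>0}$ there is $\tau\in T^+$ with
\[
v_p(\phi([\tau]))<-m_\beta v_p(\beta(\tau)).
\]
Then $x$ is non-critical.
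\item[(ii)] If $\kappa_0$ is Sen-regular, then $x$ is critical if and only if $x^\nu\in\calE^{\mathrm{oc}}$ for some $\nu\in\Lk(\kappa_0)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(i) Let $\nu\in\Lk(\kappa_0)$. Choose $\beta$ with $\nu\leq-m_\beta\beta$, and $\tau$ as in the statement. Then $v_p(\phi^\nu([\tau]))<0$. On the other hand, $J_w$ has degrees $\leq0$. By Theorem \ref{thm:morphisms} and Lemma \ref{lem:slope}, applied in weight $\kappa_0\nu$, the operator $[\tau]$ has no negative slope on the stalks of $\HC_w^\bullet(\kappa_0\nu)$. So $x^\nu\notin\calE^{\mathrm{aut}}$.

(ii) If $x$ is non-critical, Lemma \ref{lem:simple} and \eqref{eq:ss} give $H^\bullet(\Delta(\nu))_x=0$ for all $\nu\in\Lk(\kappa_0)$. If $x$ is critical, take $\nu$ minimal with $x^\nu\in\calE^{\mathrm{aut}}$. Then $x^\nu$ is non-critical and has Sen-regular weight. So $x^\nu\in\calE^{\mathrm{oc}}$ by Theorem \ref{thm:decomposition}.
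\end{proof}

For $g=2$ and a dominant weight $k$, use $U_{p,1}$ for the short simple root, where $m_\beta=k_1-k_2+1$. Use $U_{p,0}$ for the other three positive roots, where $m_\beta\geq k_2+1$. This gives the bounds stated in \S\ref{ss:main}.

\begin{Corollary}\label{cor:classical}
Let $x$ be non-critical of dominant algebraic weight $k$. In weight $k$ we have $H^q(\OD_k)_x\cong H^q(V_k)_x$ and
\[
\HC^q_w(k)_x\cong H^{q-l(w)}(\calX_n,\om^{w\cdot k}_{\mathrm{alg}})_x(\lambda_w).
\]
Thus, if $k$ is Sen-regular, Theorem \ref{thm:decomposition} specialises to the Hodge--Tate decomposition \eqref{eq:FC} at $x$.
\end{Corollary}
\begin{proof}
By Lemma \ref{lem:simple}, the map $\Delta\to V_k$ induces isomorphisms on all $H^q_v(-)_x$, and hence on $H^q(-)_x$. In particular $\ES_v$ is an isomorphism for $V_k$. By Kostant's theorem,
\[
C^\bullet(\fu_v,V_k)\simeq\bigoplus_wE_{v,w}[-l(w)],
\]
where $\om(E_{v,w})$ is the restriction of $\om_{\mathrm{alg}}^{w\cdot k}(\lambda_w)$. The map $\es_v$ is the inclusion $E_{v,v}\subset\nabla_v$ on one summand, and zero on the others. Therefore $H^{q-l(w)}_v(\om^{w\cdot k}_{\mathrm{alg}})_x(\lambda_w)$ is $\HC_w^q(k)_x$ for $v=w$, and is zero for $v\neq w$. Now use the spectral sequence of the $\calZ_i$ for the bundle $\om^{w\cdot k}_{\mathrm{alg}}$.
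\end{proof}

\subsection{The decomposition at arbitrary points}

\begin{Theorem}\label{thm:allslopes}
Let $x$ be any point of Sen-regular weight. The direct factor $H^q(I_w)_x[\lambda_w]$ is the kernel of $\Theta-\lambda_w$. It lies in $\Fil_{l(w)}$, and $\ES_w$ induces a Hecke- and Galois-equivariant isomorphism
\[
H^q(I_w)_x[\lambda_w]\cong\HC^q_w(\kappa)_x .
\]
\end{Theorem}
\begin{proof}
For $v\in W^H$ write $C^\bullet(\fu_v,I_w)=\bigoplus_{j\in\Z}C_{v,j}$, where $\mu_v$ acts on $C_{v,j}$ by $\lambda_v+j$. Each $C_{v,j}$ is a complex of graded $\fh_v$-modules. Fix an integer $b>v_p(\phi(U_p))$. Only finitely many $C_{v,j}$ contain a degree of depth smaller than $b$. By Lemma \ref{lem:slope}, the sum of all the others contributes nothing at $x$. Proposition \ref{prop:higgs} thus gives a finite direct sum
\[
H^q_v(I_w)_x=\bigoplus_jH^q_v(\om(C_{v,j}))_x .
\]
By Lemma \ref{lem:sen}, this is a Sen module, with $\Theta=\lambda_v+j$ on the $j$-th summand. Its $[\lambda_w]$-part is the summand, if there is one, for which $\lambda_v+j=\lambda_w$ at $\kappa_0$.

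Suppose that $v\neq w$. The fibre of that complex $C_{v,j}$ at $\kappa_0$ is acyclic, by Proposition \ref{prop:lie}(ii). So $H^\bullet_v(I_w)_x[\lambda_w]=0$ by Proposition \ref{prop:infinite} and Lemma \ref{lem:fibre}.

Suppose that $v=w$, so that $j=0$. The same argument applies to the cone of $\es_w\colon C_{w,0}\to\nabla_w[-l(w)]$. It shows that $\ES_w$ identifies $H^q_w(I_w)_x[\lambda_w]$ with $\HC^q_w(\kappa)_x$.

Now apply the exact functor $[\lambda_w]$ to the stalk of \eqref{eq:ss}. Only the terms indexed by $w$ remain, and $\Theta=\lambda_w$ on them. The theorem follows.
\end{proof}

Together with \eqref{eq:betti}, this proves Theorem \ref{thm:D}.

\begin{Remark}\label{rem:verma}
Let $R=L$, and let $E$ be the Verma module of $\fh$ of highest weight $\dk$. The same proof applies to $\Delta=I_1(E)$. Here $C_{1,0}$ is $E$, placed in cohomological degree $0$. So at every point of Sen-regular weight,
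\[
H^q(\Delta)_x[\lambda_1]\cong H^q_1(\om(E))_x ,
\]
where the index $1$ is the identity of $W^H$.
\end{Remark}

\subsection{Critical points for \texorpdfstring{$\GSp_4$}{GSp(4)}}
From now on $g=2$, and $w_0=1$. We use the congruence relation \cite[Chapter VII]{FC}, \cite[\S 4.11]{BCGP} in the following form. For almost all primes $\ell$, let $Q_\ell\in\mathbb{T}[X]$ be the spin Hecke polynomial, of degree $4$. Then a fixed power of $Q_\ell(\mathrm{Frob}_\ell)$ kills the \'etale cohomology of the Siegel threefold with coefficients in $\Z/p^m$, for all $m$ and all levels at $p$.

\begin{Definition}\label{def:large}
A point $x=(\kappa_0,\phi)$ has \emph{large image} if there is a continuous absolutely irreducible representation $r_x\colon\Gal_\Q\to\GL_4(L)$ with the following properties.
\begin{enumerate}
\item[(i)] For almost all $\ell$, the characteristic polynomial of $r_x(\mathrm{Frob}_\ell)$ is $\phi(Q_\ell)$.
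\item[(ii)] The Sen weights of $r_x$ at $p$ are the $\lambda_w(\kappa_0)$.
\item[(iii)] The identity component of the Zariski closure of the image does not have derived group $\Sym^3\mathrm{SL}_2$.
\end{enumerate}
\end{Definition}

\begin{Theorem}\label{thm:converse}
Let $x$ be a point of regular weight with large image. Then $H^q(\OD_\kappa)_x=0$ for $q>3$, and the following are equivalent.
\begin{enumerate}
\item[(a)] The point $x$ is non-critical.
\item[(b)] The conclusions of Theorem \ref{thm:decomposition} hold at $x$.
\item[(c)] The composition $H^3(\OD_\kappa)_x\to H^3_{w_3}(\OD_\kappa)_x\xrightarrow{\ES_{w_3}}\HC^3_{w_3}(\kappa)_x$ is surjective.
\end{enumerate}
If $\kappa_0=k$ is dominant algebraic, they are also equivalent to:
\begin{enumerate}
\item[(d)] The map $H^3(\OD_k)_x\to H^3(V_k)_x$ is bijective.
\end{enumerate}
\end{Theorem}
\begin{proof}
In Steps 1 and 2 we take $R=L$. Let $\mathcal{C}$ be the category of graded $\fg$-modules of finite length whose constituents occur in $\Delta$.

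\smallskip
\noindent\textbf{Step 1: if $M\in\mathcal{C}$ and $H^q(M)_x\neq0$, then $H^q(M)_x[\lambda_w]\neq0$ for every $w$.}
The argument is modelled on the semisimplicity arguments of Boston--Lenstra--Ribet and Nekov\'a\v{r}; compare \cite[\S 4.11]{BCGP}. Write $H^q(M)_x=\mathsf{V}\otimes\Cp$ as in \eqref{eq:betti}. The sheaf $M^\circ/p^m$ becomes constant at infinite level. By the Hochschild--Serre spectral sequence, a power of $Q_\ell(\mathrm{Frob}_\ell)$ independent of $m$ kills its cohomology. Passing to the limit, we see that $\phi(Q_\ell)(\mathrm{Frob}_\ell)$ is nilpotent on $\mathsf{V}$.

Let $\sigma$ be an irreducible constituent of $\mathsf{V}\otimes_L\overline{L}$. Let $\mathbf{G}$ be the Zariski closure of the image of $r_x\oplus\sigma$, with maximal torus $\mathbf{T}$. By Chebotarev's theorem, for every $\gamma\in\mathbf{G}$ the eigenvalues of $\sigma(\gamma)$ are among those of $r_x(\gamma)$. So every $\mathbf{T}$-weight of $\sigma$ is a weight of $r_x$.

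The restriction of $r_x$ to $\mathbf{G}^\circ$ is a sum of $\mathbf{G}$-conjugates of one irreducible representation of dimension $1$, $2$ or $4$. It is not a symmetric cube, so its weights form a single Weyl orbit. Hence the normaliser of $\mathbf{T}$ in $\mathbf{G}$ permutes the weights of $r_x$ transitively. It preserves the set of weights of $\sigma$, so the two sets of weights are equal. The Sen operator of $r_x\oplus\sigma$ lies in $\mathrm{Lie}(\mathbf{G})\otimes\Cp$ \cite{Sen1}. Therefore $\sigma$ and $r_x$ have the same set of Sen weights.

\smallskip
\noindent\textbf{Step 2: $H^q(M)_x=0$ for $M\in\mathcal{C}$ and $q\neq3$.}
Let $\nu\in\Lk(\kappa_0)\cup\{0\}$. Sheaf cohomology with supports in a locus of the threefold $\calX_n$ vanishes outside degrees $[0,3]$. Apply Remark \ref{rem:verma}, and Theorem \ref{thm:allslopes} for $I_{w_3}=\nabla$, in weight $\kappa_0\nu$. With Step 1 they give
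\[
H^q(\Delta(\nu))_x=0\quad(q>3),\qquad H^q(\nabla(\nu))_x=0\quad(q<3).
\]
Now $S(\nu)$ is a quotient of $\Delta(\nu)$ and a submodule of $\nabla(\nu)$, and the other constituents of these modules are smaller. By induction on $\nu$, the two long exact sequences give $H^q(S(\nu))_x=0$ for $q>3$ and for $q<3$. This proves the claim.

Thus $\mathsf{F}(M)=H^3(M)_x$ is an exact functor on $\mathcal{C}$. By Proposition \ref{prop:criteria}(ii),
\begin{equation}\label{eq:noncrit}
x\text{ is non-critical}\iff\mathsf{F}(S(\nu))=0\text{ for all }\nu\in\Lk(\kappa_0).
\end{equation}
The vanishing for $q>3$ in a family follows from Lemma \ref{lem:fibre}.

\smallskip
\noindent\textbf{Step 3: the equivalences.}
Theorem \ref{thm:decomposition} gives (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) is clear. Assume (c). By Step 2 and Theorem \ref{thm:allslopes}, $\HC^q_{w_3}(\kappa_0)_x=0$ for $q>3$. So specialisation is surjective on $\HC^3_{w_3}$ by Lemma \ref{lem:fibre}, and (c) holds in weight $\kappa_0$. There the map factors as
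\[
\mathsf{F}(\Delta)\to\mathsf{F}(\nabla)\to\HC^3_{w_3}(\kappa_0)_x .
\]
The second arrow is an isomorphism on $[\lambda_{w_3}]$-parts, by Theorem \ref{thm:allslopes}. So the first arrow is surjective on these parts. The image of $\Delta\to\nabla$ is $S(0)$, whence $\mathsf{F}(\nabla/S(0))[\lambda_{w_3}]=0$. By Step 1, $\mathsf{F}(\nabla/S(0))=0$. Every $S(\nu)$ with $\nu\in\Lk(\kappa_0)$ is a constituent of $\nabla/S(0)$, so \eqref{eq:noncrit} gives (a).

Finally, (d) says that $\mathsf{F}$ kills the kernel of $\Delta\to V_k$. This is equivalent to (a) by \eqref{eq:noncrit}.
\end{proof}

In particular, the decomposition fails at every point of $\calE^{\mathrm{oc}}$ with large image and dominant weight $k$ which does not occur in $H^3(V_k)$. We end by showing that (c) does fail somewhere, without any hypothesis on Galois representations.

\begin{Example}\label{ex:failure}
We use two known facts about cusp forms. Finite-slope overconvergent cusp forms deform over open subsets of the weight space, and specialisation from such families is surjective \cite[Theorem 1.1]{AIP}. For an algebraic weight, the cuspidal finite-slope cohomology attached to $w_3$ vanishes in positive degrees \cite[Theorem 1.2.1(4)]{BP}.

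At any tame level there is a classical cusp form of large weight and of level prime to $p$. By the first fact, there are finite-slope cusp forms in all nearby weights. These include a weight $(k_2-1,k_1+1)=k+\nu$ with $k_1\geq k_2>0$. Here $\nu=-(k_1-k_2+1)\alpha$, and $\alpha$ is the positive root of $H$. Let $x$ be the point of weight $k$ such that $x^\nu$ is the eigensystem of such a form. In weight $k$ there is an exact sequence
\[
0\to E\to\nabla_{w_3}\to\nabla_{w_3}(\nu)\to0
\]
with $E$ finite-dimensional. By the second fact, the form lifts to a cusp form $f\in\HC^3_{w_3}(k)_x$. It is not a section of $\om(E)$.

On the other hand, $\Delta/\fu_{w_3}\Delta$ is generated over $\fh_{w_3}$ by its highest weight vector. So $\es_{w_3}$ takes values in $E$, and $f$ is not in the image of $\ES_{w_3}$. Since $f$ is the specialisation of a family, the map in (c) is not surjective at $x$. Thus the decomposition of \cite{DRW2} does not extend to the whole eigenvariety.
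\end{Example}

\begin{thebibliography}{BCGP}

\bibitem[AIP]{AIP} F. Andreatta, A. Iovita and V. Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. \textbf{181} (2015).

\bibitem[AIS]{AIS} F. Andreatta, A. Iovita and G. Stevens, \emph{Overconvergent Eichler--Shimura isomorphisms}, J. Inst. Math. Jussieu \textbf{14} (2015).

\bibitem[AL]{AL} H. H. Andersen and N. Lauritzen, \emph{Twisted Verma modules}, Studies in memory of Issai Schur, Progr. Math. \textbf{210} (2003).

\bibitem[BB81]{BB1} A. Beilinson and J. Bernstein, \emph{Localisation de $\mathfrak{g}$-modules}, C. R. Acad. Sci. Paris \textbf{292} (1981).

\bibitem[BB83]{BB2} A. Beilinson and J. Bernstein, \emph{A generalization of Casselman's submodule theorem}, Representation theory of reductive groups, Progr. Math. \textbf{40} (1983).

\bibitem[BCGP]{BCGP} G. Boxer, F. Calegari, T. Gee and V. Pilloni, \emph{Modularity theorems for abelian surfaces}, arXiv:2502.20645.

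\bibitem[BP]{BP} G. Boxer and V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem[CHJ]{CHJ} P. Chojecki, D. Hansen and C. Johansson, \emph{Overconvergent modular forms and perfectoid Shimura curves}, Doc. Math. \textbf{22} (2017).

\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic adic spaces: some foundational results}, arXiv:1912.09836.

\bibitem[DRW21]{DRW1} H. Diao, G. Rosso and J.-F. Wu, \emph{Perfectoid overconvergent Siegel modular forms and the overconvergent Eichler--Shimura morphism}, arXiv:2106.00094.

\bibitem[DRW25]{DRW2} H. Diao, G. Rosso and J.-F. Wu, \emph{Overconvergent Eichler--Shimura morphisms for $\mathrm{GSp}_4$}, arXiv:2506.02643.

\bibitem[Fal]{Fal} G. Faltings, \emph{Hodge--Tate structures and modular forms}, Math. Ann. \textbf{278} (1987).

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

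\bibitem[Han]{Han} D. Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, J. Reine Angew. Math. \textbf{730} (2017).

\bibitem[HM]{HM} H. Hecht and D. Mili\v{c}i\'c, \emph{On the cohomological dimension of the localization functor}, Proc. Amer. Math. Soc. \textbf{108} (1990).

\bibitem[Hum]{Hum} J. E. Humphreys, \emph{Representations of semisimple Lie algebras in the BGG category $\mathcal{O}$}, Amer. Math. Soc., 2008.

\bibitem[Pan]{Pan} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[PS]{PS} V. Pilloni and B. Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'e. \textbf{40} (2016).

\bibitem[RC1]{RC1} J. E. Rodr\'iguez Camargo, \emph{$p$-adic Eichler--Shimura maps for the modular curve}, Compos. Math. \textbf{159} (2023).

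\bibitem[RC2]{RC2} J. E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, J. Eur. Math. Soc. \textbf{28} (2026); numbering as in arXiv:2205.02016.

\bibitem[RC3]{RC3} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[Sen80]{Sen1} S. Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. \textbf{62} (1980).

\bibitem[Sen93]{Sen2} S. Sen, \emph{An infinite dimensional Hodge--Tate theory}, Bull. Soc. Math. France \textbf{121} (1993).

\bibitem[Shao]{Shao} X. Shao, \emph{Log blow-ups and global resolutions in rigid geometry}, arXiv:2610.31265.

\bibitem[Zhao]{Zhao} R. Zhao, \emph{Perfectoid unitary Shimura varieties and $p$-adic Eichler--Shimura map I}, arXiv:2602.22189.

\end{thebibliography}

\end{document}
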